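# The linear lower bound for nodal volume holds for Lipschitz coefficients, and for no weaker modulus of continuity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Z. Wang recently proved that the nodal volume of a Euclidean harmonic function is bounded below linearly in its doubling index. We prove this sharp bound for all second-order elliptic equations with Lipschitz leading coefficients and bounded lower-order terms, and we show that it fails for every weaker modulus of continuity. We also compare the nodal volume, from both sides, with the integral of a local wave number, and we extend Wang's sharp bound for the positivity set to analytic coefficients.

## 1. Introduction

Let $n\ge3$ and $B_r=B(0,r)\subset\mathbb R^n$. We consider real solutions $u\in W^{2,2}_{\rm loc}$, $u\not\equiv0$, of
$$a:D^2u+b\cdot\nabla u+Vu=0,\tag{1.1}$$
where $a:D^2u=\sum a_{ij}\partial_i\partial_ju$, the matrix $a$ is symmetric, and
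$$\Lambda^{-1}I\le a\le\Lambda I,\qquad \operatorname{Lip}(a),\ \|b\|_\infty,\ \|V\|_\infty\le\Lambda .$$
This class includes divergence-form equations with Lipschitz $a$. It is preserved by the rescalings $u(x_0+r\,\cdot)$ with $r\le1$. Unless stated otherwise, constants depend only on $n$ and $\Lambda$. Write
$$Z=\{u=0\},\qquad \mathcal N(u)=\log_2\frac{\sup_{B_1}|u|}{\sup_{B_{1/2}}|u|}.$$

### Previous results

Suppose $u(0)=0$. Logunov [Lo2] proved Nadirashvili's conjecture $\mathcal H^{n-1}(Z\cap B_2)\ge c$ for harmonic functions, including those of smooth metrics. For large $\mathcal N$ his method gives $\exp(c\log\mathcal N/\log\log\mathcal N)$. Decio [De] extended the constant lower bound to Lipschitz leading coefficients; see also [LWY].

For the Euclidean Laplacian, Logunov, Priya and Sartori [LPS] obtained $c_\varepsilon\mathcal N^{1-\varepsilon}$ and recorded the conjecture that the true bound is $c\mathcal N$. Wang [W, Theorem 1.4] proved this conjecture. His proof uses holomorphic extension, and so does not apply to non-analytic coefficients. To my knowledge, no lower bound by a positive power of $\mathcal N$ has been published even for $C^\infty$ coefficients. The linear *upper* bound holds for analytic coefficients [DF, Li], but fails for smooth ones according to the recent preprints [OA].

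For Euclidean harmonic functions, Wang also proved the sharp estimate $|\{u>0\}\cap B_{1/2}|\ge c(\log(1+\mathcal N))^{1-n}$ [W, Theorem 1.6], extending the planar theorem of [NPS]. For variable coefficients the known bound is of order $\mathcal N^{1-n}$ [Ma, De].

### New results

**Theorem 1.** *If $u$ solves (1.1) in $B_2$, then*
$$\mathcal N(u)\le C\bigl(1+\mathcal H^{n-1}(Z\cap B_2)\bigr).$$
*If moreover $u(0)=0$, then $\mathcal H^{n-1}(Z\cap B_2)\ge c\,(1+\mathcal N(u))$.*

The functions $\operatorname{Re}(x_1+ix_2)^k$ show that the linear order is optimal.

The proof gives a finer statement. Put
$$m(E)=\log\sup_E|u|,\qquad D(x,r)=m(B(x,10nr))-m(B(x,r)).$$
For a large constant $N_0(n,\Lambda)$, fixed in Section 2, define the *local wavelength*
$$\rho(x)=\sup\{r\in[0,\tfrac1{20n}]: D(x,s)\le N_0\text{ for all }0<s\le r\}.$$

**Theorem 2.** *If $u$ solves (1.1) in $B_2$, then*
$$c\,\mathcal H^{n-1}(Z\cap B_{1/2})\le\int_{B_1}\frac{dx}{\rho(x)}\le C\bigl(1+\mathcal H^{n-1}(Z\cap B_2)\bigr).$$

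The left inequality follows readily from known results. The right one appears to be new even for harmonic functions.

The Lipschitz hypothesis in (1.1) cannot be weakened.

**Theorem 3.** *Let $\omega$ be a concave modulus of continuity with $\omega(t)/t\to\infty$ as $t\to0$. There is $C=C(n,\omega)$ with the following property. For every $\varepsilon>0$ there are a smooth symmetric matrix $a$ and a smooth $u\not\equiv0$ on $B_2$ such that*
$$\tfrac12I\le a\le CI,\qquad |a(x)-a(y)|\le C\omega(|x-y|),\qquad a:D^2u=0,\qquad u(0)=0,$$
*and $1+\mathcal H^{n-1}(Z\cap B_2)\le\varepsilon\,\mathcal N(u)$.*

Using Theorem 1, we also extend Wang's second estimate.

**Theorem 4.** *Suppose in addition that $a,b,V$ extend holomorphically, with modulus at most $\Lambda$, to the $\Lambda^{-1}$-neighbourhood of $B_1$ in $\mathbb C^n$. If $u$ solves (1.1) in $B_1$ and $u(0)=0$, then*
$$|\{u>0\}\cap B_{1/2}|\ge c\,\bigl(\log(2+\mathcal N(u))\bigr)^{1-n}.$$

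This order is optimal by [W, Proposition 6.6]. We do not claim Theorem 4 for non-analytic coefficients.

**Corollary 5.** *Let $M$ be a closed connected smooth Riemannian $n$-manifold, and let $\varphi\not\equiv0$ satisfy $\Delta\varphi+\lambda\varphi=0$ with $\lambda\ge2$. Put $r=r_0\lambda^{-1/2}$, where $r_0(M)>0$ is small. Then, with $c=c(M)>0$,*
$$\mathcal H^{n-1}(\{\varphi=0\})\ge c\sqrt\lambda\int_M\log\frac{\sup_{B(x,2r)}|\varphi|}{\sup_{B(x,r)}|\varphi|}\,dx .$$
*If $M$ is real-analytic, then every geodesic ball $B$ centred at a zero of $\varphi$ satisfies*
$$\operatorname{Vol}(\{\varphi>0\}\cap B)\ge c(\log\lambda)^{1-n}\operatorname{Vol}(B).$$

The first estimate extends Roy-Fortin's lower bound for surfaces [RF]. The second improves Mangoubi's factor $\lambda^{-(n-1)/2}$ [Ma] in the analytic case.

### Method

Call a cube *active* if its doubling index exceeds $N_0$, and consider the sum of $\ell(Q)^{n-1}$ over the active cubes of all sizes. We show that this sum dominates the growth of $u$ (Lemma 7). Active cubes of bounded index carry essentially disjoint pieces of $Z$. The remaining active cubes contribute only a small fraction of the sum (Lemma 8), so they can be absorbed. There is no induction on scales for the nodal volume, and hence no accumulated loss.

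## 2. Tools

We use standard elliptic theory from [GT]: interior $W^{2,p}$ estimates, Harnack's inequality and Hopf's lemma.

Cubes are closed and parallel to the axes. A cube $Q$ has side $\ell(Q)$ and centre $x_Q$. Let $Q^t$ be the concentric cube of side $(2t+1)\ell(Q)$. Set
$$N(Q)=\sup\{D(x,r):x\in Q,\ 0<r\le\operatorname{diam}Q\}.$$
Then $N(q)\le N(Q)$ whenever $q\subset Q$.

Let $u$ solve (1.1) in $B_2$. The following known facts hold for all cubes $Q\subset B_{7/4}$ whose side is below a constant depending on $n,\Lambda$.

**(P1) Doubling** ([GL]; [De, §3]). There is an integer $\kappa\ge1$ such that
$$N(Q)\le C\bigl(1+m(Q^\kappa)-m(Q)\bigr).\tag{2.1}$$
This is the almost monotonicity of the doubling index. At $x\in Q$, the index at any radius up to $10n\operatorname{diam}Q$ is controlled by the index at a radius $R=C\ell(Q)$, and $Q\subset B(x,R)\subset B(x,2R)\subset Q^\kappa$.

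**(P2) Cube counting** ([Lo1, Theorem 5.1]; for (1.1), [GR, Theorem 4.1] and [De, §3]). There are an integer $A\ge2$ and constants $\gamma,N_0>0$ with the following property. If $Q$ is divided into $A^n$ equal cubes $q$, then at most $\frac12A^{n-1}$ of them satisfy
$$N(q)>\max\{N(Q)/(1+\gamma),\,N_0\}.$$

The restrictions on $V$ in [De] are immaterial here. Locally one can divide $u$ by a solution with values in $[\frac12,2]$ and bounded gradient. This removes $V$ and changes all indices by a bounded amount, which is absorbed by decreasing $\gamma$ and increasing $N_0$.

### Active cubes

From now on, cubes of *generation* $j\ge0$ are the cubes $\ell_0A^{-j}(\nu+[0,1]^n)$, $\nu\in\mathbb Z^n$. All cubes and balls used in Sections 3 and 4 lie within distance $C\ell_0$ of $B_{3/2}$, with $C$ independent of $\ell_0$. We fix $\ell_0(n,\Lambda)$ so small that (P1) and (P2) apply to all of them.

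Call $Q$ *active* if $N(Q)>N_0$. The parent of an active cube is active. If $u$ has no zero in $Q^{\kappa+1}$, then Harnack's inequality and (2.1) give $N(Q)\le C$. Enlarging $N_0$, we may therefore assume that
$$N_0>\log(30n),\qquad\text{and}\qquad Z\cap Q^{\kappa+1}\ne\varnothing\ \text{ for every active }Q.\tag{2.2}$$

Let $\mathcal A_k(Q)$ be the set of active descendants of $Q$ lying $k$ generations below it. Choose $p\ge1$ with $A(1+\gamma)^{-p}\le\frac14$, and put $\vartheta=\frac12+\frac1{2(1+\gamma)}<1$. Then
$$\sum_{q\in\mathcal A_k(Q)}N(q)^p\,\ell(q)^{n-1}\le(3/4)^kN(Q)^p\,\ell(Q)^{n-1},\tag{2.3}$$
$$\sum_{q\in\mathcal A_k(Q)}N(q)\,|q|\le\vartheta^kN(Q)\,|Q|.\tag{2.4}$$
Indeed, every active child has index at most $N(Q)$, and all but at most $\frac12A^{n-1}$ of them have index at most $N(Q)/(1+\gamma)$. This gives the case $k=1$, and the general case follows by iteration.

Next, if cubes $q,q'$ of generations $j\ge j'$ intersect, then
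$$|m(q)-m(q')|\le C(1+j-j')\max\{N(q),N(q')\}.\tag{2.5}$$
To see this, take $x\in q\cap q'$. Since $B(x_q,\ell(q)/2)\subset q$ and $B(x,\operatorname{diam}q)\subset B(x_q,5n\ell(q))$, we have
$$m(q)\le m(B(x,\operatorname{diam}q))\le m(q)+N(q).$$
The same holds for $q'$. The values of $m$ on the two balls centred at $x$ differ by at most $C(j-j')N(q')$. This proves (2.5).

Applying (2.5) along chains of cubes in $Q^\kappa$, and then (2.1), gives
$$N(Q)\le C\bigl(1+\max\{N(q):q\subset Q^\kappa,\ \ell(q)=\ell(Q)/A\}\bigr).\tag{2.6}$$

### A regular piece of the nodal set

**Lemma 6.** *Let $U$ be a bounded connected open set, let $F\subset U$ be compact, and let $M\ge0$. There is $\delta=\delta(n,\Lambda,U,F,M)>0$ with the following property. Suppose $u$ solves (1.1) in $U$, vanishes somewhere in $F$, and satisfies $0<\sup_U|u|\le e^M\sup_F|u|$. Then there is $z\in Z$ with $\nabla u(z)\neq0$, $B(z,2\delta)\subset U$, and*
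$$|\nabla u-\nabla u(z)|\le\tfrac15|\nabla u(z)|\quad\text{on }B(z,2\delta).$$
*Consequently $\mathcal H^{n-1}(Z\cap B(z,\delta))\ge c\delta^{n-1}$ and $|\{u>0\}\cap B(z,\delta)|\ge c\delta^n$.*

*Proof.* Suppose $u_j$ is a counterexample for $\delta=1/j$, normalized by $\sup_F|u_j|=1$. Along a subsequence, $u_j\to u_\infty$ in $C^1_{\rm loc}(U)$ and weakly in $W^{2,2n}_{\rm loc}$. We may also assume that the leading coefficients converge locally uniformly and the other coefficients converge weak-$*$. Thus $u_\infty\not\equiv0$ solves an equation of the form (1.1), and it has a zero in $U$.

There is an open ball, compactly contained in $U$, on which $u_\infty\ne0$ and whose boundary contains a zero $z_\infty$. Hopf's lemma gives $\nabla u_\infty(z_\infty)\ne0$; no sign condition on $V$ is needed at a zero. Hence the $u_j$ have zeros $z_j\to z_\infty$ at which the gradient condition holds with a fixed $\delta$. This is a contradiction.

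For the consequences, let $e=\nabla u(z)/|\nabla u(z)|$. If $y\perp e$ and $|y|\le t\le\delta/2$, then $u(z+y-te)<0<u(z+y+te)$ for $t>0$. This gives the volume bound. It also shows that the projection of $Z\cap B(z,\delta)$ along $e$ contains a disc of radius $\delta/2$. ∎

## 3. Growth forces many active cubes

For $k\ge0$ put
$$s_k(Q,t)=\ell(Q)^{1-n}\sum\bigl\{\ell(q)^{n-1}:\ q\text{ active},\ q\subset Q^t,\ \ell(q)=A^{-k}\ell(Q)\bigr\}.$$

**Lemma 7.** *There is an integer $\kappa_1\ge\kappa$ such that*
$$N(Q)\le C\Bigl(1+\sum_{k\ge0}s_k(Q,\kappa_1)\Bigr).$$

Step 2 below is related to the tunnel argument of [Lo2]. Step 3 is an iteration in the style of Domar [Do]; compare [LP].

*Proof.* Measure lengths in units of $\ell(Q)$, and count generations from that of $Q$. Let $P=Q^{\kappa_1}$, where $\kappa_1$ is chosen in Step 3. Put $\Sigma=\sum_ks_k(Q,\kappa_1)$, which is finite by (2.3).

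A *leaf* is an inactive cube in $P$ that either has generation $0$ or is a child of an active cube in $P$ of generation at least $0$. The leaves have disjoint interiors. By (2.4) they cover almost all of $P$. Define $W=m(q)$ on the interior of each leaf $q$.

**Step 1.** We claim that every cube $q\subset P$ of generation at least $0$ satisfies
$$m(q)\le\frac1{|q|}\int_qW+CN(q),\tag{3.1}$$
with $C$ independent of $\kappa_1$.

If $q$ is inactive, it lies in a leaf, so $m(q)\le W$ on its interior. If $q$ is active, then almost every $x\in q$ lies in a chain of successive children $q=q_0\supset q_1\supset\dots\supset q_k$ ending in a leaf. By (2.5),
$$0\le m(q)-W(x)\le C\sum_{i<k}N(q_i).$$
Integrating and using (2.4) gives (3.1). It also shows that $W\in L^1(P)$.

**Step 2.** We bound the mean oscillation of $W$. Consider the segments $I$ that cross $P$ parallel to a fixed coordinate axis. Let $\nu(I)$ be the number of active cubes in $P$, of generation at least $0$, that meet $I$. Integration over the transverse variables gives $\int\nu(I)\,dI=\Sigma$.

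For almost every $I$, the number $\nu(I)$ is finite and $I$ lies in no grid hyperplane. Such a segment passes successively through leaves $q_1,\dots,q_h$, where $h\le C+A\nu(I)$. Let $g_i$ be the generation of $q_i$.

Suppose $g_i>g_{i+1}$. The ancestors of $q_i$ of generations $g_{i+1},\dots,g_i-1$ are active, and their interiors are disjoint from $q_{i+1}$. So $I$ exits all of them when it passes from $q_i$ to $q_{i+1}$. Similarly, if $g_i<g_{i+1}$, then $I$ enters $g_{i+1}-g_i$ active cubes at that point. Each cube is entered and exited only once, and therefore
$$\sum_i|g_i-g_{i+1}|\le2\nu(I).$$
Leaves have index at most $N_0$, so (2.5) gives $\operatorname{osc}_IW\le C(1+\nu(I))$. Changing one coordinate at a time, we obtain
$$\int_P\int_P|W(x)-W(y)|\,dx\,dy\le C(1+\Sigma).$$
Multiply $u$ by a positive constant so that $\int_PW=0$. Then
$$\int_P|W|\le H,\qquad\text{where } H:=C(1+\Sigma)\ge1.\tag{3.2}$$

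**Step 3.** Let $q\subset P$ have generation $j$. By (3.1), (3.2) and (2.1),
$$m(q)\le A^{nj}H+C_1\bigl(1+m(q^\kappa)-m(q)\bigr),$$
where $C_1$ is independent of $\kappa_1$. With $\tau=C_1/(1+C_1)<1$, this gives
$$m(q)\le\tau\,m(q^\kappa)+A^{nj}H.$$
Let $f(t)=\max\{m(Q^t),0\}$. If $t\le\kappa_1$ is a multiple of $A^{-j}$, then $Q^t$ is a union of cubes of generation $j$. Hence
$$f(t)\le\tau f(t+\kappa A^{-j})+A^{nj}H.\tag{3.3}$$

Choose an integer $J$ with $\tau^J\le\frac12A^{-n}$, and set $\kappa_1=(1+2J)\kappa$. Define $t_0=\kappa$ and $t_{j+1}=t_j+J\kappa A^{-j}$, so that $t_j\le\kappa_1$. Applying (3.3) $J$ times yields
$$A^{-nj}f(t_j)\le\tfrac12A^{-n(j+1)}f(t_{j+1})+JH.$$
Since $f$ is bounded on $[0,\kappa_1]$, iteration gives $m(Q^\kappa)\le2JH$.

On the other hand, $W\le m(Q)$ almost everywhere on $Q$, so $m(Q)\ge\int_QW\ge-H$. Now (2.1) gives $N(Q)\le CH$. ∎

The next lemma replaces the sum over generations by a supremum with summable weights. This is what permits absorption.

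**Lemma 8.** *With $\kappa_2=4\kappa_1$,*
$$N(Q)^{1/2}\le C\Bigl(1+\sup_{k\ge0}\frac{s_k(Q,\kappa_2)}{(k+1)^2}\Bigr).$$

*Proof.* Let $K$ be the expression in parentheses. Put $t_j=2\kappa_1\sum_{0\le i<j}A^{-i}\le\kappa_2$, and
$$F_j=2+\max\{N(q):q\subset Q^{t_j},\ \ell(q)=A^{-j}\ell(Q)\}.$$
The sequence $(F_j)$ is bounded, by the monotonicity of $N$.

Let $q$ attain the maximum in $F_j$. Then $q^{2\kappa_1}\subset Q^{t_{j+1}}$. By (2.6), every cube $q'\subset q^{\kappa_1}$ of the same size as $q$ has $N(q')\le CF_{j+1}$. Thus (2.3) gives
$$s_k(q,\kappa_1)\le C(3/4)^kF_{j+1}^p.$$
The definition of $K$ gives a second bound:
$$s_k(q,\kappa_1)\le A^{(n-1)j}s_{j+k}(Q,\kappa_2)\le CKA^{nj}(k+1)^2.$$
Apply Lemma 7 to $q$. Use the second bound for $k\le C\log F_{j+1}$ and the first for larger $k$. We obtain
$$F_j\le CKA^{nj}(\log F_{j+1})^3\le CKA^{nj}F_{j+1}^{1/2}.$$
Since $(F_j)$ is bounded, iteration gives
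$$\log F_0\le\sum_{j\ge0}2^{-j}\log(CKA^{nj})\le2\log K+C.$$
As $F_0=2+N(Q)$, the lemma follows. ∎

## 4. Proofs of Theorems 1 and 2

Put $\mu=\mathcal H^{n-1}(Z\cap B_2)$ and $d(Q)=\frac32-|x_Q|$.

**Proposition 9.** *We have*
$$S:=\sum_{Q\text{ active},\ d(Q)>0}d(Q)\,\ell(Q)^{n-1}\le C(1+\mu).$$

*Proof.* The sum $S$ is finite, by (2.3) applied to the finitely many relevant cubes of generation $0$. Put $\kappa_3=\kappa_2+\kappa+2$, and let $N_1$ be a large constant to be chosen. We split the cubes in $S$ into three classes.

**Boundary cubes** are those with $d(Q)\le2\operatorname{diam}Q^{\kappa_3}$. There are at most $C\ell^{1-n}$ of them of side $\ell$, and each contributes at most $C\ell^n$. Summing over the generations, their total contribution is at most $C$.

**Tame cubes** are the non-boundary cubes $Q$ such that $N(Q')\le N_1$ for every $Q'\subset Q^{\kappa+2}$ of the same size as $Q$. By (2.5), a tame cube satisfies $m(Q^{\kappa+2})-m(Q)\le CN_1$. By (2.2), $Q^{\kappa+1}$ contains a zero.

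Apply Lemma 6, rescaled, with $U=\operatorname{int}Q^{\kappa+2}$ and $F=Q^{\kappa+1}$. We get $\delta=\delta(N_1)$ and a zero $z_Q$ such that the set
$$E_Q=Z\cap B(z_Q,\delta\ell(Q))\subset Q^{\kappa+2}$$
has measure at least $c\delta^{n-1}\ell(Q)^{n-1}$.

We claim that the sets $E_Q$ have bounded overlap. For a zero $z$ with $\nabla u(z)\ne0$, let $R(z)$ be the largest $R$ such that $B(z,R)\subset B_2$ and
$$|\nabla u-\nabla u(z)|\le\tfrac12|\nabla u(z)|\quad\text{on }B(z,R).$$
Let $z\in E_Q$. The gradient condition in Lemma 6 gives $R(z)\ge\delta\ell(Q)$. For an upper bound, note that $B(x,10nr)\subset B(z,R(z))$ implies
$$\sup_{B(x,r)}|u|\ge|u(x)|+\tfrac r2|\nabla u(z)|,\qquad \sup_{B(x,10nr)}|u|\le|u(x)|+15nr|\nabla u(z)|,$$
and so $D(x,r)\le\log(30n)<N_0$. Since $Q$ is active, this forces $R(z)\le C\ell(Q)$.

Thus $z$ determines the generation of $Q$ up to $C(N_1)$ possibilities. In each generation, only boundedly many cubes satisfy $z\in Q^{\kappa+2}$. This proves the claim. Hence the tame cubes contribute at most $C(N_1)\mu$.

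**Remaining cubes.** For such a cube $Q$, some $Q'\subset Q^{\kappa+2}$ of the same size has $N(Q')>N_1$. If $N_1$ is large, Lemma 8 applied to $Q'$ gives
$$1\le CN_1^{-1/2}\sum_{k\ge0}\frac{s_k(Q,\kappa_3)}{(k+1)^2}.$$
Every $q\subset Q^{\kappa_3}$ has $d(q)\ge d(Q)/2$, because $Q$ is not a boundary cube. Therefore
$$d(Q)\ell(Q)^{n-1}\le CN_1^{-1/2}\sum_{k\ge0}\frac1{(k+1)^2}\sum_{\substack{q\subset Q^{\kappa_3}\text{ active}\\ \ell(q)=A^{-k}\ell(Q)}}d(q)\ell(q)^{n-1}.$$
A given pair $(q,k)$ occurs for at most $(2\kappa_3+1)^n$ cubes $Q$. So the remaining cubes contribute at most $CN_1^{-1/2}S$, with $C$ independent of $N_1$.

Altogether,
$$S\le C+C(N_1)\mu+CN_1^{-1/2}S.$$
Choose $N_1$ so that the last coefficient is at most $\frac12$. Since $S<\infty$, the proposition follows. ∎

**Proof of Theorem 1.** Let $Q$ have generation $0$ and meet $B_1$. Then $Q^{\kappa_1}\subset B_{5/4}$, since $\ell_0$ is small. Lemma 7 and Proposition 9 give $N(Q)\le C(1+\mu)$. Applying (2.5) along a chain of such cubes gives
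$$m(B_1)-m(B_{1/2})\le C(1+\mu),$$
which is the first assertion.

Now suppose $u(0)=0$. If $\mu\le1$, then $\mathcal N(u)\le C$, and Lemma 6 with $U=B_1$ and $F=\overline{B_{1/2}}$ gives $\mu\ge c$. So $\mu\ge c$ in all cases, and the second assertion follows from the first. ∎

**Proof of Theorem 2.** If $x\in B_1$ lies in an inactive cube $Q$, then $\rho(x)\ge\operatorname{diam}Q$. Taking the largest such cube, we get
$$\frac1{\rho(x)}\le C+C\sum_{Q\ni x,\ Q\text{ active}}\frac1{\ell(Q)}.$$
(If there is no such cube, the right side is infinite.) Integration and Proposition 9 give the right inequality.

For the left inequality, let $x$ lie in the concentric half of a cube $Q\subset B_1$. Fix $C_2$ with $Q^\kappa\subset B(x,C_2\ell(Q))$ for all such $x$. If $\rho(x)>C_2\ell(Q)$, then
$$m(Q^\kappa)-m(Q)\le m(B(x,C_2\ell(Q)))-m(B(x,\ell(Q)/4))\le CN_0.$$
By (2.1), $N(Q)\le N_2$ for some constant $N_2\ge N_0$. Hence $\rho\le C_2\ell(Q)$ on the concentric half of every $Q\subset B_1$ with $N(Q)>N_2$. Summing a geometric series at each point gives
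$$\sum_{Q\subset B_1,\ N(Q)>N_2}\ell(Q)^{n-1}\le C\int_{B_1}\frac{dx}{\rho(x)}.\tag{4.1}$$

By (2.3), the maximal cubes $q$ with $N(q)\le N_2$ cover $B_{1/2}$ up to an $\mathcal H^{n-1}$-null set. Each of them satisfies $\mathcal H^{n-1}(Z\cap q)\le C\ell(q)^{n-1}$, by the upper bound for solutions of bounded doubling index ([HS]; [GR, Theorem 4.2]). Each one that meets $B_{1/2}$ has generation $0$ or is a child of a cube in (4.1). The cubes of generation $0$ contribute at most $C\le C'\int_{B_1}\rho^{-1}$. Summing completes the proof. ∎

## 5. Proof of Theorem 3

It suffices to treat $n=3$, since one can add variables on which nothing depends. We construct a solution whose nodal set lies in a thin tube. The device of alternating between oscillations in two directions goes back to Pliś [Pl] and Miller [Mi].

Use cylindrical coordinates $(r,\theta,t)$ in the region $r,|t|\le3$. We choose three parameters in order: $\delta$ small, then $\eta$ small, then $k$ large. In this section, constants without subscripts are absolute.

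**The profile.** Let $h(r)$ be smooth and nondecreasing, with $h=0$ for $r\le11\delta$ and $h=\log(10/\delta)$ for $r\ge12\delta$. Put
$$g=\log r-h,\qquad w=t+g(r),\qquad\sigma=|\nabla w|=\sqrt{1+g'^2}.$$
Then
$$\int_{9\delta}^{14\delta}\sigma\,r\,dr\le C\delta\log(1/\delta).\tag{5.1}$$
We use the orthonormal frame
$$e_0=\nabla w/\sigma,\qquad e_1=e_\theta,\qquad e_2=(e_r-g'e_t)/\sigma.$$
Let $a^0=I+r^2e_1\otimes e_1$. Its Cartesian entries are polynomials independent of all the parameters.

**The modes.** Let $\eta=3\delta/J$ with $J$ large and even, and put $r_j=10\delta+j\eta$ for $0\le j\le J$. Call $\{r_0\le r\le r_J\}$ the *shell*. Take a smooth partition of unity $\chi_0(r),\dots,\chi_J(r)$ such that $\chi_0=1$ for $r\le r_0$, $\chi_J=1$ for $r\ge r_J$, and, within the shell, $\chi_j$ is supported in $|r-r_j|\le2\eta/3$. Define phases as follows.

- For odd $j$, let $\phi_j=r-g'(r_j)t$.
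- For even $j$, let $\phi_j=\mu_j\theta$, where $\mu_j$ is rational and within $\eta$ of the value of $r\sigma/\sqrt{1+r^2}$ at $r_j$. This function equals $1$ wherever $h'=0$, and we take $\mu_0=\mu_J=1$.

Put $\zeta_j=\nabla w+i\nabla\phi_j$. For $|r-r_j|\le\eta$ we have
$$\zeta_j=\sigma e_0+i\frac{\mu_j}re_1\quad(j\text{ even}),\qquad \zeta_j=\sigma(e_0+ie_2)+O_\delta(\eta),\ \ \zeta_j\cdot e_1=0\quad(j\text{ odd}).$$
In both cases the error $a^0:\zeta_j\otimes\zeta_j$ is a function of $r$ of size $O_\delta(\eta)$, with derivative $O_\delta(1)$. It is real for even $j$, and it vanishes for $j=0,J$.

**First correction.** For even $j$, cancel this error by adding a real multiple of $e_1\otimes e_1$ to $a^0$. This does not affect the odd modes.

For odd $j$, add $\alpha\,e_2\otimes e_2+\beta(e_0\otimes e_2+e_2\otimes e_0)$, with real $\alpha(r),\beta(r)$. This does not affect the even modes. Its pairing with $\zeta_j\otimes\zeta_j$ is
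$$\sigma^2(-\alpha+2i\beta)+O_\delta(\eta)(|\alpha|+|\beta|),$$
so for small $\eta$ we can solve for $\alpha,\beta$ and cancel the error.

Multiply the $j$th correction by a cutoff that equals $1$ on $|r-r_j|\le2\eta/3$, is supported in $|r-r_j|<\eta$, and has derivative $O(1/\eta)$. Cutoffs of the same parity have disjoint supports. The sum $a^1$ of the corrections is supported in the interior of the shell and satisfies
$$|a^1|\le C_\delta\eta,\qquad|\nabla a^1|\le C_\delta,\qquad(a^0+a^1):\zeta_j\otimes\zeta_j=0\ \text{ on }\operatorname{supp}\chi_j\cap\{r>0\}.\tag{5.2}$$

**Second correction.** Let $k$ be a large multiple of the denominators of all the $\mu_j$. Set
$$v=e^{kw}\sum_j\chi_j\cos(k\phi_j),\qquad\tilde a=a^0+a^1+\frac{r^2}{k-1}e_1\otimes e_1.$$
Off the shell and near its boundary, $v$ is a constant multiple of $e^{kt}\operatorname{Re}(x_1+ix_2)^k$. In particular $v$ is smooth across the axis. In these regions $\Delta v=k^2v$ and
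$$r^2e_1\otimes e_1:D^2v=v_{\theta\theta}+rv_r=(k-k^2)v,$$
so $\tilde a:D^2v=0$ there.

Near the shell, write
$$k^{-2}e^{-kw}D^2v=X+Y,\qquad X=\operatorname{Re}\sum_j\chi_je^{ik\phi_j}\zeta_j\otimes\zeta_j.$$
Direct differentiation gives
$$|X|+k^{-1}|\nabla X|+k|Y|+|\nabla Y|\le C_{\delta,\eta}.$$

At each point at most one even and one odd mode are present, with weights $\chi_{\rm ev}+\chi_{\rm odd}=1$. In the frame $(e_0,e_1,e_2)$, only the even mode contributes to $X_{11},X_{01}$, and only the odd mode contributes to $X_{22},X_{02}$. The formulas for $\zeta_j$ give
$$|X_{11}|+|X_{01}|\ge c\sigma^2\chi_{\rm ev},\qquad|X_{22}|+|X_{02}|\ge c\sigma^2\chi_{\rm odd}.$$
Hence, for large $k$, near the shell,
$$|D^2v|\ge c(k\sigma)^2e^{kw},\qquad|D^3v|\le C(k\sigma)^3e^{kw}.\tag{5.3}$$

Define
$$a^2=-\frac{\tilde a:(X+Y)}{|X+Y|^2}\,(X+Y)$$
on the shell, and $a^2=0$ elsewhere. This matrix is smooth, and $a=\tilde a+a^2$ satisfies $a:D^2v=0$. By (5.2) we have $(a^0+a^1):X=0$. Consequently
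$$|a^2|\le C_{\delta,\eta}/k,\qquad|\nabla a^2|\le C_{\delta,\eta}.$$

If $|f|\le Ms$ and $|\nabla f|\le M$, then the concavity of $\omega$ gives
$$|f(x)-f(y)|\le2M\min\{s,|x-y|\}\le2M\frac s{\omega(s)}\,\omega(|x-y|).$$
Apply this to $a^1$ with $s=\eta$, and to $a^2$ with $s=1/k$. Recall that $s/\omega(s)\to0$. Choosing $\eta$ small and then $k$ large, we make $a-a^0$ as small as we wish, both uniformly and in the $\omega$-seminorm. Thus $a$ has the required bounds, independently of $\delta$.

**Growth.** Let $P=(10\delta,0,0)$ and $u=v-(10\delta)^k$. Then $u(P)=0$ and $a:D^2u=0$.

In $B(P,2)\cap\{r\ge12\delta\}$ we have $e^w\le3e^2\delta/10<10\delta$, so $u<0$ there. In $B(P,\frac12)$ we have $|u|\le2(12\delta\sqrt e)^k$. On the vertical line through $P$ we have $u=(10\delta)^k(e^{kt}-1)$. Since $\sqrt e>1.2$, it follows that
$$\mathcal N\bigl(u(P+\cdot)\bigr)\ge ck.$$

**Nodal area.** The area of a rectifiable surface is controlled by the integrals of its intersection numbers with lines in three uniformly independent directions.

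In the core $\{r\le10\delta,\ |t|\le2\}$, almost every line parallel to a coordinate axis contains at most $k$ zeros. The coordinate projections of the core have area $O(\delta)$. So the core contributes at most $Ck\delta$.

Now take a ball centred at a point $x$ of the shell, of radius $c_1/(k\sigma(x))$ with $c_1$ small. By (5.3), there is a cone of directions $e$, of fixed aperture, such that $\partial_e^2u\ne0$ throughout the ball. The nodal set in the ball is rectifiable, since its singular part lies in the smooth surface $\{\partial_eu=0\}$. It meets each line in one of these directions at most twice. Its area is therefore at most $C(k\sigma(x))^{-2}$.

Cover the shell by such balls with bounded overlap, and use (5.1). Together with the core estimate, this gives
$$\mathcal H^2(Z\cap B(P,2))\le Ck\,\delta\log(1/\delta).$$
Choosing $\delta$ small in terms of $\varepsilon$, taking $k$ large, and translating $P$ to the origin proves Theorem 3. ∎

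## 6. Proof of Theorem 4

We follow the scheme of [W], which first treats balls of stable growth and then sums over layers. Theorem 1 replaces the small-cube estimate used there. The next lemma is a variant of [W, Lemma 2.1], and we include a version of Wang's proof.

**Lemma 10.** *Let $I\ni0$ be a bounded open interval, and let $T_k\to\infty$. Let $f_k$ be holomorphic in a fixed complex neighbourhood of $\overline I$ and real on $I$, with $|f_k|\le e^{CT_k}$ and $|f_k(0)|=1$. Suppose that $f_k'/(T_kf_k)\to0$ in measure on $I$. Then there is no interval $I'\subset I$ of positive length on which $|f_k|\le e^{-T_k}$ for all $k$.*

*Proof.* The subharmonic functions $v_k=T_k^{-1}\log|f_k|$ are bounded above and vanish at $0$. They are therefore bounded in $L^1_{\rm loc}$ near $\overline I$. So, in a fixed open rectangle containing $\overline I$, the function $f_k$ has $O(T_k)$ zeros $\alpha$, and
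$$v_k=\operatorname{Re}h_k+T_k^{-1}\sum_\alpha\log|z-\alpha|$$
with $h_k$ holomorphic and locally uniformly bounded.

Replace each zero in the upper half-plane by its conjugate. This gives positive measures $\nu_k$ of bounded mass, supported in a fixed compact subset of the closed lower half-plane, such that
$$U_k(z):=\operatorname{Re}h_k(z)+\int\log|z-\alpha|\,d\nu_k(\alpha)$$
equals $v_k$ on $I$. Pass to a subsequence with $h_k\to h$ and $\nu_k\rightharpoonup\nu$, and define $U$ from $h,\nu$ in the same way.

Let $R^+$ be the upper half of a slightly smaller rectangle containing $\overline I$. For a large constant $C_0$, the functions
$$F_k(z)=iC_0-h_k'(z)-\int\frac{d\nu_k(\alpha)}{z-\alpha}$$
satisfy $\operatorname{Im}F_k\ge1$ in $R^+$. They converge there to the corresponding function $F$.

On $I$ we have $\operatorname{Re}F_k=-v_k'$, except at finitely many points. So the bounded harmonic functions $\arg(F_k/i)$ have boundary values tending to $0$ in $L^1(I)$. It follows that $|\arg(F/i)|$ is at most $\pi/2$ times the harmonic measure of $\partial R^+\setminus I$. By Schwarz reflection applied to $\log(F/i)$, the function $F$ extends holomorphically across $I$, and $\operatorname{Re}F=0$ on $I$.

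In $R^+$ we have $U_x=-\operatorname{Re}F$ and $U_y=\operatorname{Im}F-C_0$. Hence $U(x+iy)$ tends, as $y\downarrow0$, to a finite constant $U_0$ independent of $x\in I$. By monotone convergence, $U=U_0$ at every point of $I$.

Upper semicontinuity of the kernel gives $0=\limsup U_k(0)\le U_0$. Suppose that $I'$ exists. Since $\alpha\mapsto\int_{I'}\log|x-\alpha|\,dx$ is continuous,
$$U_0|I'|=\lim\int_{I'}v_k\le-|I'|.$$
This is a contradiction. ∎

We need two classical facts. Suppose that the coefficients satisfy the hypothesis of Theorem 4 on $B_4$.

**(A1)** A solution $u$ in $B_4$ extends holomorphically to a fixed complex neighbourhood of $\overline{B_{15/4}}$, where it is bounded by $C\sup_{B_4}|u|$ ([Hö, §7.5]; [DF]).

**(A2)** If this extension is bounded by $e^{CT}$ with $T\ge1$, and $\sup_{B_3}|u|=1$, then $\mathcal H^{n-1}(Z\cap B_{15/4})\le C'T$ ([DF], [Li]).

**Lemma 11.** *For such coefficients there are $T_0,c>0$ with the following property. If $u$ solves (1.1) in $B_4$, and for some $T\ge T_0$*
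$$m(B_1)\le m(B_3)-T,\qquad m(B_4)\le m(B_3)+2T,$$
*then $|\{u>0\}\cap B_4|\ge c$.*

*Proof.* Normalize $m(B_3)=0$. We claim that there is an integer $k=k(n,\Lambda)\ge16$ such that, whenever $T\ge k^2$, the set
$$X=\{x\in B_{7/2}:\operatorname{dist}(x,Z)<k/T\}$$
has measure at least $1/k$.

Suppose not. For each $k\ge16$ choose a counterexample $u_k$, with parameter $T_k\ge k^2$ and $|X_k|<1/k$. On $B_{7/2}\setminus X_k$, Harnack's inequality and the gradient estimate give
$$|\nabla u_k|\le C(T_k/k)|u_k|.$$
Choose $x_k\in\overline{B_3}$ with $|u_k(x_k)|=1$. Then $|x_k|>1$. Put $I=(-\frac14,4)$. For every $\epsilon>0$, polar coordinates about $x_k$ give
$$\int_{S^{n-1}}\bigl|\{t\in I:x_k+te\in X_k\}\bigr|\,de\le C\epsilon+C\epsilon^{1-n}|X_k|.$$
So the left side tends to $0$.

The directions of the rays from $x_k$ that meet $B_{1/2}$ have measure at least $c$. Among them we can therefore choose $e_k$ with $|\{t\in I:x_k+te_k\in X_k\}|\to0$. The segment $x_k+Ie_k$ lies in $\overline{B_{13/4}}$, and it contains a subsegment of length $1$ in $B_1$. Along a subsequence, the corresponding parameter intervals contain a common interval $I'$ of positive length. By (A1), the functions $f_k(t)=u_k(x_k+te_k)$ contradict Lemma 10. This proves the claim.

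Fix this $k$, and put $T_0=k^2$ and $r=k/T\le\frac1{16}$. By (A2) and Fubini's theorem,
$$\int_{B_{7/2}}\mathcal H^{n-1}(Z\cap B(x,4r))\,dx\le Cr^nT=Ckr^{n-1}.$$
Hence there is $X'\subset X$, with $|X'|\ge1/(2k)$, on which $\mathcal H^{n-1}(Z\cap B(x,4r))\le Ck^2r^{n-1}$.

For $x\in X'$, Theorem 1 gives $m(B(x,2r))-m(B(x,r))\le Ck^2$. The ball $B(x,r)$ contains a zero, so Lemma 6 gives $|\{u>0\}\cap B(x,2r)|\ge cr^n$. Integrating over $X'$ and using Fubini's theorem again proves the lemma. ∎

**Proof of Theorem 4.** We may assume $\mathcal N(u)<\infty$. For $\frac38\le R\le\frac12$, put $\psi(R)=m(B_R)-m(B_{3/8})$. The three-ball inequality, a standard consequence of [GL], states that
$$m(B_{1/2})\le\alpha\,m(B_{3/8})+(1-\alpha)m(B_1)+C$$
for some $\alpha\in(0,1)$. Hence $\psi(\frac12)\le C(1+\mathcal N(u))$.

If $\psi(\frac{13}{32})\le T_0$, then Lemma 6 with $U=B_{13/32}$ and $F=\overline{B_{3/8}}$ gives $|\{u>0\}\cap B_{1/2}|\ge c$, and we are done.

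Otherwise, let $R_j$ be the least radius with $\psi(R_j)=(2^j-1)T_0$. Let $J\ge1$ be the last index for which $R_J$ exists and is less than $\frac12$, and set $R_{J+1}=\frac12$. Then $J\le C\log(2+\mathcal N(u))$. The gaps $d_j=R_{j+1}-R_j$, $0\le j\le J$, sum to $\frac18$, and $d_0\le\frac1{32}$.

Call $j\in\{1,\dots,J\}$ *good* if $d_j\ge d_{j-1}/2$. The gaps with $j\ge1$ that are not good sum to at most $\frac1{16}$. So the good gaps sum to at least $\frac1{32}$.

For a good $j$, let $x$ maximize $|u|$ on $\overline{B_{R_j}}$. Then $|x|>R_{j-1}\ge R_j-2d_j$. Since $3d_j\le R_j$, the point $y_j=(R_j-3d_j)x/|x|$ satisfies
$$B(y_j,d_j)\subset B_{R_{j-1}},\qquad x\in\overline{B(y_j,3d_j)}\subset\overline{B_{R_j}},\qquad B(y_j,4d_j)\subset B_{R_{j+1}}.$$
Lemma 11, rescaled and with $T=2^{j-1}T_0$, gives
$$|\{u>0\}\cap B(y_j,4d_j)|\ge cd_j^n.$$

On $B(y_j,4d_j)$ the distance to the origin lies in $I_j=[R_j-7d_j,R_j+7d_j]$. The intervals $I_j$ with $j$ good cover a set of length at least $\frac1{32}$. By Vitali's lemma there is a disjoint subfamily, indexed by a set $G$, with $\sum_{j\in G}d_j\ge c$. The corresponding balls are disjoint, so Hölder's inequality gives
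$$|\{u>0\}\cap B_{1/2}|\ge c\sum_{j\in G}d_j^n\ge cJ^{1-n}\ge c\bigl(\log(2+\mathcal N(u))\bigr)^{1-n}.\qquad∎$$

## 7. Proof of Corollary 5

On geodesic balls of radius at most $4r$, use rescaled normal coordinates. The eigenvalue equation then has the form (1.1), with $\Lambda$ independent of $\lambda$. Theorem 1 gives
$$\log\frac{\sup_{B(x,2r)}|\varphi|}{\sup_{B(x,r)}|\varphi|}\le C+Cr^{1-n}\mathcal H^{n-1}(\{\varphi=0\}\cap B(x,4r)).$$
The integral of the right side over $M$ is at most $C+Cr\,\mathcal H^{n-1}(\{\varphi=0\})$. Since $r\,\mathcal H^{n-1}(\{\varphi=0\})\ge c$ by [Lo2], the first estimate follows.

Now let $M$ be analytic. Doubling indices of $\varphi$ are at most $C\sqrt\lambda$ [DF]. So Theorem 4 gives the second estimate for balls of radius at most $r$ centred at zeros. The zero set is $C\lambda^{-1/2}$-dense in $M$. Hence a fixed fraction of any larger ball centred at a zero is filled by disjoint balls of radius $r$ centred at zeros. Summing over these balls finishes the proof. ∎
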